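\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{proximity}{The proximity problem}
\newtheorem*{tripod}{The tripod problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sz}{sz}
\newcommand{\case}[1]{\medskip\noindent{\bf Case #1.}\ }
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}\ }

\begin{document}

\title{Conjugacy in hyperbolic-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

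\begin{abstract}
We solve the conjugacy problem in every extension of a virtually torsion-free hyperbolic group by a virtually polycyclic group, and show that centralizers in these groups are finitely generated and computable. This covers all groups $F_n\rtimes\Z^k$. It follows that every virtually solvable subgroup of $\Aut(F_n)$ is orbit decidable, which answers a question of Bogopolski, Martino and Ventura.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification: 20F10, 20F65, 20F67}\\
\emph{Key words and phrases:} conjugacy problem, free-by-abelian groups, hyperbolic groups, orbit decidability
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. To solve the \emph{conjugacy problem} in $G$ is to give an algorithm which reads words $u$ and $v$ and reports whether $uw=wv$ for some $w\in G$. Such $w$, if there are any, form a coset of the centralizer $C_G(u)$. We say that \emph{centralizers are computable} when an algorithm can produce, from $u$, a finite generating set for $C_G(u)$.

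We study these problems for extensions
\[
1\longrightarrow H\longrightarrow G\stackrel{\pi}{\longrightarrow} Q\longrightarrow 1
\]
in which $H$ is hyperbolic. The first examples are the free-by-cyclic groups $F_n\rtimes\Z$. Some restriction on $Q$ is needed, since Miller \cite{Mi} constructed groups $F_n\rtimes F_m$ with unsolvable conjugacy problem. Following \cite{BMV}, call $A\le\Aut(H)$ \emph{orbit decidable} if one can decide, given $h,h'\in H$, whether some element of $A$ takes $h$ to a conjugate of $h'$.

We prove two theorems.

\begin{theorem}\label{main}
Suppose $G$ has a normal subgroup $H$ which is hyperbolic and virtually torsion-free, and that $G/H$ is virtually polycyclic. Then $G$ has solvable conjugacy problem, and its centralizers are finitely generated and computable.
\end{theorem}

\begin{theorem}\label{orbit}
If $H$ is a torsion-free hyperbolic group, then every subgroup of $\Aut(H)$ with virtually polycyclic image in $\Out(H)$ is orbit decidable. In particular, every virtually solvable subgroup of $\Aut(F_n)$ is orbit decidable, and every orbit undecidable subgroup of $\Aut(F_n)$ contains $F_2$.
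\end{theorem}

Earlier work on Theorem~\ref{main} concerns the case $Q=\Z$. The conjugacy problem for free-by-cyclic groups was solved in \cite{BMMV}; see also \cite{BG}. Bridson, Riley and Sale \cite{BRS} gave a polynomial-time solution, with linear conjugator length, for the mapping tori of the automorphisms $a_1\mapsto a_1$, $a_i\mapsto a_ia_{i-1}$. Surface-by-cyclic groups belong to Pr\'eaux's work on 3-manifolds, beginning with \cite{Pr}. Recently Martino \cite{Ma} treated $H\rtimes\Z$ for $H$ torsion-free, hyperbolic and one-ended, and announced a plan to remove the last hypothesis. We know of no earlier solution for the groups $F_n\rtimes\Z^2$.

The general criterion of Bogopolski, Martino and Ventura \cite[Theorem~3.1]{BMV} shows where the difficulties lie. It reduces conjugacy in $G$ to twisted conjugacy in $H$ and orbit decidability, but only when each non-trivial element of $Q$ generates a subgroup of finite index in its centralizer. This fails in $\Z^2$, where a single instance of the conjugacy problem gives infinitely many twisted conjugacy problems. Orbit decidability is a second obstacle. Brinkmann \cite{Br} proved it for cyclic subgroups of $\Aut(F_n)$, and \cite[Question~5]{BMV} asks about virtually solvable subgroups. Theorem~\ref{orbit} answers that question.

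Our proof does not call on any of these algorithms. A conjugator from $u$ to $v$ gives a sequence of conjugates of $u$. If these were all short, a finite search would find them. We allow them to become long, and show that each long excursion can be replaced by one jump, to the centre of a triangle whose vertices move along three cosets of abelian subgroups of $G$. We then use actions of $G$ on trees to confine these centres to finitely many more such cosets.

Several ingredients have precedents. Tracking the displacement of points under an automorphism goes back to Goldstein and Turner \cite{GT}, and centres of triangles were used to build sections of extensions by Mosher \cite{Mo}. Our use of homotheties and their invariant rays follows \cite{GJLL}. The trees come from JSJ theory and from Guirardel and Horbez \cite{GH}. Section~\ref{poly} adapts an argument of Alibegovi\'c \cite{Al}.

Our results are qualitative. The algorithm depends on $G$ and includes searches for which we have no time bound. So we do not obtain the polynomial running time or linear conjugator length that \cite{BRS} anticipates for free-by-cyclic groups.

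\section{Reduction to two problems about lifts}\label{reduction}

Until Section~\ref{alg}, $H$ is torsion-free and hyperbolic, and $Q$ is finitely generated and virtually abelian. We count the trivial group as cyclic.

Fix a word length $|\cdot|$ on $H$. Each \emph{fibre} $\pi^{-1}(q)$ is the vertex set of a copy of the Cayley graph of $H$, with metric $d(x,y)=|x^{-1}y|$. Distances and geodesics $[x,y]$ between elements of $G$ are always taken in a fibre. For $x,y,z$ in one fibre, the \emph{centre} $\mu(x,y,z)$ is the point $xh$ that minimizes the sum of the distances to $x$, $y$ and $z$, with $h$ shortlex least. Left multiplication by $G$ preserves $d$ and commutes with $\mu$.

A \emph{lift} of a free abelian subgroup $B\le Q$ is a homomorphism $\sigma\colon B\to G$ with $\pi\sigma=\mathrm{id}_B$. A \emph{flat} is a set $\sigma(B)g$, where $\sigma$ is a lift and $g\in G$. Points are flats. A bounded neighbourhood of a flat is a finite union of flats.

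\begin{proximity}
Given lifts $\sigma,\sigma'$ of $B$ and a number $N$, find finitely many cosets $B_jb_j\subseteq B$ which cover $\{b : d(\sigma(b),\sigma'(b))\le N\}$ and are such that $\sigma=\sigma'$ on each subgroup $B_j$.
\end{proximity}

Note that $\sigma(b)^{-1}\sigma'(b)$ is constant on each of these cosets.

\begin{tripod}
Given lifts $\sigma_1,\sigma_2,\sigma_3$ of $B$, find finitely many flats in $\pi^{-1}(B)$ whose union contains $\mu(\sigma_1(b),\sigma_2(b),\sigma_3(b))$ for every $b\in B$.
\end{tripod}

Theorem~\ref{main} will follow from three propositions.

\begin{prop}\label{two}
For each such $G$ there are algorithms solving the proximity and tripod problems. If $H$ is not cyclic, then some subgroup of finite index in $Q$ has a lift.
\end{prop}

\begin{prop}\label{abelian}
Suppose $H$ is not cyclic. There is an algorithm which, given $u,v\in G$ with $\pi(u)=\pi(v)$ and an abelian subgroup $P\le Q$ containing $\pi(u)$, decides whether $uw=wv$ for some $w\in\pi^{-1}(P)$, and computes a finite generating set for the centralizer of $u$ in $\pi^{-1}(P)$.
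\end{prop}

\begin{prop}\label{vabelian}
Every polycyclic subgroup of $\Out(H)$ is virtually abelian.
\end{prop}

Section~\ref{prelim} sets up an induction for Proposition~\ref{two}, which is carried out in Sections~\ref{simplicial} and~\ref{real}. Section~\ref{bridge} deduces Proposition~\ref{abelian}. Section~\ref{poly} proves Proposition~\ref{vabelian}, and Section~\ref{alg} assembles the algorithm.

\section{Preliminaries: coarse geometry, cosets, and trees}\label{prelim}

\subsection{Conventions}

A quantity is \emph{bounded} if it has an upper bound that can be computed from the input to the problem at hand. In particular the bound does not depend on the variable $b\in B$. Points at bounded distance are \emph{near} each other. Finitely many pieces of data about $G$ are built into our algorithms.

Centralizers of non-trivial elements of $H$ are cyclic, and maximal cyclic subgroups are malnormal and quasiconvex. We also use the following standard facts about the fibres, all with computable constants; see \cite{BrH}.
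\begin{enumerate}[(H1)]
\item Quasi-isometric embeddings take geodesics near geodesics, coarsely preserving order, and take centres near centres. This applies to right multiplication by a given $g\in G$, which is a bi-Lipschitz map between fibres.
\item If $p$ is near both $[x,y]$ and $[x,z]$, then $\mu(p,y,z)$ is near $\mu(x,y,z)$.
\item Let $Y$ be quasiconvex. If $[x,y]$ passes near $Y$, or if the closest-point projections of $x$ and $y$ to $Y$ are far enough apart, then $[x,y]$ passes near both projections.
\item A broken geodesic with bounded Gromov products at its corners and long enough segments lies near the geodesic joining its ends, with its corners in order.
\end{enumerate}

\begin{lemma}\label{coset}
Let $B'\le B$ and $b_0\in B$. Solving either problem for those $b$ that lie in $B'b_0$ reduces to solving it for the restrictions of the lifts to $B'$.
\end{lemma}

\begin{proof}
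Fix $g\in\pi^{-1}(b_0)$. For each of the given lifts $\sigma$ and all $b'\in B'$, the point $\sigma(b'b_0)$ is near $\sigma(b')g$. Apply (H1) to right multiplication by $g$.
\end{proof}

So we may always pass to a subgroup of finite index in $B$, or in $Q$. We will argue by induction on the rank of $B$, the case $B=1$ being trivial. This lets us discard any \emph{slab} $\{b:|\theta(b)|\le n\}$, where $\theta\colon B\to\Z$ is a non-zero homomorphism. We may also conjugate all the lifts by one element of $H$.

\subsection{Trees}

Give the pair $(G,H)$ \emph{level} $0$ if $H$ is cyclic or $Q$ has finite image in $\Out(H)$. Otherwise give it level $1$ if $H$ is free, level $2$ if $H$ is one-ended, and level $3$ in the remaining case. One pair is \emph{simpler} than another if its triple
\[
(\text{level},\ \text{minimal number of generators of }H,\ \text{Hirsch length of }Q)
\]
is lexicographically smaller. When $G$ acts on a tree, $G_x$ and $H_x$ denote the stabilizers of $x$.

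\begin{prop}\label{trees}
Suppose $(G,H)$ has positive level. After replacing $Q$ by a free abelian subgroup of finite index, and $G$ by its preimage, one of the following holds.
\begin{enumerate}
\item[(S)] $G$ acts on a bipartite simplicial tree $T$. There are finitely many $G$-orbits of vertices and edges, and each is an $H$-orbit. For each vertex $\nu$, the group $H_\nu$ is quasiconvex and $(G_\nu,H_\nu)$ is simpler than $(G,H)$. The vertices of one colour are called \emph{walls}. For each wall $\omega$, the group $H_\omega$ is trivial or maximal cyclic, and the $H$-stabilizers of the edges at $\omega$ have finite index in it. No non-trivial element of $H$ fixes two walls.
\item[(R)] There is an epimorphism $\chi\colon Q\to\Z$ such that, for each choice of sign, $G$ acts by homotheties on a complete $\R$-tree $T$, with $g$ scaling distances by $\lambda^{\pm\chi\pi(g)}$. Here $\lambda>1$ is an algebraic number depending on the sign, $H$ has no fixed point, and:
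\begin{enumerate}[\rm(a)]
\item No non-trivial element of $H$ fixes a direction at a point of $T$. Thus $H_x=1$ unless $x$ is a branch point.
\item There are finitely many $G$-orbits of directions at branch points, and each is an $H$-orbit. For each branch point $x$, the group $H_x$ is quasiconvex and $(G_x,H_x)$ is simpler than $(G,H)$.
\item For a suitable base point $o$, the numbers $d_T(go,g'o)$ can be computed to any precision.
\end{enumerate}
\end{enumerate}
In case {\rm(S)} let $o$ be any vertex. In both cases there is a constant $\kappa$ such that
\begin{equation}\label{bbt}
d_T(zo,[xo,yo])\le\kappa\quad\text{whenever } x,y\in H \text{ and } z\in[x,y].
\end{equation}
\end{prop}

\begin{proof}
This collects known results. Assume $Q$ is free abelian. Whenever there are finitely many $H$-orbits, passing to finite index makes them $G$-orbits.

\case{1} $H$ is one-ended and is not a closed surface group.

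The canonical JSJ tree of cylinders is $\Aut(H)$-invariant and bipartite, with infinite cyclic edge groups and quasiconvex vertex groups. The vertices of one colour have pairwise distinct maximal cyclic stabilizers. Each other vertex is a surface vertex, with free stabilizer, or is rigid, and then $G_\nu$ has finite image in $\Out(H_\nu)$. See \cite{Bo,GL}, or the summary in \cite[\S4]{Ma}. The tree is not a point, because $\Out(H)$ is infinite. So (S) holds.

\case{2} $H$ is a closed surface group.

We use Nielsen--Thurston theory \cite{BLM,FLP,Wu}. Take $\varphi$ of infinite order in the image of $Q$. If $\varphi$ is reducible, then $Q$ preserves its canonical reduction system, and the dual tree gives (S) once we put a wall at the midpoint of each edge. If $\varphi$ is pseudo-Anosov, then its centralizer is virtually cyclic, and the completed trees dual to its two foliations give (R). Here $o$ is the image of a singular point, and $d_T(o,ho)$ is the transverse measure of a geodesic in a singular flat surface with algebraic parameters.

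\case{3} $H$ is a non-trivial free product.

Among the proper free factor systems whose members' conjugacy classes are preserved by a subgroup of finite index in $Q$, choose a maximal one, $\FF$. (It may be empty if $H$ is free.) If $H=H_1*H_2$ with $\FF=\{[H_1],[H_2]\}$, or $H=H_1*\Z$ with $\FF=\{[H_1]\}$, then the Bass--Serre tree of the one-edge splitting is invariant. Subdividing its edges gives (S).

Otherwise, by \cite[Theorem~1]{GH}, a finitely generated subgroup of $\Out(H,\FF)$ either virtually preserves the conjugacy class of a proper $(H,\FF)$-free factor or contains a fully irreducible element. By maximality, the image of $Q$ contains a fully irreducible $\varphi$. Represent it by a train track map $f$, with stretch factor $\Lambda$, on a Grushko $(H,\FF)$-tree $S$ \cite{BH,FM}. Let $T$ be the completed $\R$-tree defined by the pseudometric $\lim\Lambda^{-n}d_S(f^nx,f^ny)$. For every Grushko tree $S'$ there is $k>0$ such that translation lengths satisfy
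\[
\Lambda^{-n}\|\varphi^n(h)\|_{S'}\longrightarrow k\|h\|_T\qquad(h\in H);
\]
see \cite{BFH1,FMS}. Taking $S'=S\psi$ shows that each $\psi$ commuting with $\varphi$ rescales the length function of $T$. So $G$ acts on $T$ by homotheties.

Before completion, $T$ is arational \cite[Theorems~3.4 and~4.1]{GH}. It has trivial arc stabilizers, point stabilizers that are in $\FF$ or cyclic, and finitely many orbits of directions at branch points; see \cite{GaL,Ho} and \cite[Theorem~2.22]{Gu}. This gives (a) and (b). For an arational tree, the scaling homomorphism has cyclic image, and its kernel consists of the elements that are not fully irreducible \cite[Lemma~6.2, Proposition~6.3, Corollary~6.12]{GH}. Hence the trees built from $\varphi$ and $\varphi^{-1}$ have scaling homomorphisms with the same kernel in $Q$. As $\varphi$ expands one and contracts the other, we obtain $\chi$.

For (c), let $o$ be the image of a vertex of $S$ with non-trivial stabilizer. If there is none, the image of $Q$ is virtually cyclic \cite{BFH1} and we use a vertex whose $H$-orbit is $f$-periodic. After passing to finite index, $Go=Ho$. Each $g$ can be written in $HG_o$ by a search, so it suffices to compute $d_T(o,ho)$. Applying $f$ does not increase the number of illegal turns in a path, and causes a bounded cancellation at each. So the limit defining $d_T(o,ho)$ converges at an explicit geometric rate.

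\smallskip
Property \eqref{bbt} is bounded backtracking. For simplicial trees it holds because a geodesic whose image meets an edge twice stays, in the meantime, close to a coset of its quasiconvex stabilizer. It passes to the train track limit by bounded cancellation \cite{GJLL,Ho}. For surfaces it holds because flat geodesics project monotonically to $T$.
\end{proof}

\begin{lemma}\label{walllift}
In case {\rm(S)}, after a further passage to finite index, each wall $\omega$ has abelian stabilizer, and so there is a lift $\tau_\omega\colon Q\to G_\omega$.
\end{lemma}

\begin{proof}
We may assume that $H_\omega=\langle c\rangle$ is infinite and central in $G_\omega$. For $x\in H$, let $c^{p(x)}$ be a closest point of $\langle c\rangle$ to $x$. Conjugation by a generator of $G_\omega$ is a quasi-isometry fixing $\langle c\rangle$ pointwise, so it changes $p$ by a bounded amount. For fixed $h\in H\smallsetminus\langle c\rangle$, malnormality gives $p(c^nhc^{-n})=n+O(1)$. Thus $\langle c\rangle$ is undistorted in $G_\omega$. If $g,g'\in G_\omega$ and $[g,g']=c^k$, then $[g^n,g'^n]=c^{kn^2}$, and so $k=0$.
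\end{proof}

\subsection{The start of the induction}\label{base}

We prove Proposition~\ref{two} assuming it for all simpler pairs. Up to conjugacy each pair refers to finitely many simpler ones, so only finitely many trees are built into the algorithm for $G$. If all the given lifts lie in the stabilizer of one vertex or branch point, then induction, quasiconvexity and (H1) solve the problem.

Suppose the given lifts normalize a cyclic subgroup $\langle c\rangle\le H$ and differ by elements of it, as happens when $H$ is cyclic. On a subgroup of index at most two, $b\mapsto\sigma(b)^{-1}\sigma'(b)$ is a homomorphism to $\langle c\rangle$, and cosets of its kernel solve the proximity problem. The centre of three points of $\sigma_1(b)\langle c\rangle$ is near one of them, which solves the tripod problem.

In the other case of level $0$ we may assume $G=H\times\zeta(Q)$ for a lift $\zeta$. Each lift has the form $b\mapsto\zeta(b)c^{\theta(b)}$, with $\langle c\rangle$ maximal cyclic and $\theta$ a homomorphism. Distinct maximal cyclic subgroups have bounded projections to each other. So the centre of the $\sigma_i(b)$ is near one of them or near $\zeta(b)$. For the proximity problem, either the two lifts have the same $\langle c\rangle$, a case just treated, or both $\theta(b)$ and $\theta'(b)$ are bounded and we use cosets of $\ker\theta\cap\ker\theta'$.

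The last assertion of Proposition~\ref{two} is now clear. Use $\zeta$ at level $0$, use $\tau_\omega$ in case (S), and use the stabilizer of a direction at a branch point in case (R).

\section{Solving the two problems: simplicial trees}\label{simplicial}

Assume (S). We can compute in $T$, as membership in quasiconvex subgroups of $H$ is decidable. For a wall $\omega$, the group $G_\omega$ meets the fibre over $b$ in $\tau_\omega(b)H_\omega$, which is quasiconvex with a constant independent of $b$. Let $\pr_\omega$ be closest-point projection to this set.

\begin{lemma}\label{cross}
Fix vertices $\nu,\nu'$ and a wall $\omega$. If $x$ and $y$ lie in one fibre and $\omega\in[x\nu,y\nu']$, then $[x,y]$ passes near $\pr_\omega(x)$.
\end{lemma}

\begin{proof}
Let $K$ be the finite subtree spanned by $\nu$, $\nu'$ and the images of $\nu$ under the generators of $H$ and their inverses. The union of the $zK$, for $z\in[x,y]$, is connected and so contains $\omega$. For some such $z$, then, $z^{-1}\omega$ is one of the finitely many points of $K\cap H\omega$. So $zh\in G_\omega$ for some $h\in H$ of bounded length. Now apply (H3).
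\end{proof}

\begin{lemma}\label{wall}
Suppose $\sigma(B)\le G_\nu$, and $\omega$ is a wall adjacent to $\nu$.
\begin{enumerate}[\rm(i)]
\item Given $N$, we can cover $\{b:d(\sigma(b),G_\omega)\le N\}$ by finitely many cosets of subgroups $B'$ with $\sigma(B')\le G_\omega$.
\item We can cover $\pr_\omega(\sigma(B))$ by finitely many flats $\tau(B')g$ with $B'\le B$ and $\tau(B')\le G_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $H_\omega=1$, then $G_\omega=\tau_\omega(Q)\le G_\nu$. Part (i) is then a proximity problem in $G_\nu$, and (ii) is trivial. Otherwise take $c\ne1$ in $H_\nu\cap H_\omega$.

(i) Since $G_\omega$ centralizes $c$, a bound on $d(\sigma(b),G_\omega)$ gives a bound on $d(\sigma(b),c\sigma(b)c^{-1})$. The proximity problem in $G_\nu$ yields cosets of subgroups $B'$ such that $\sigma(B')$ centralizes $c$. Then $\sigma(B')$ fixes $\omega$, the only wall fixed by $c$.

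(ii) Replace $c$ by a high power. The projections of $c^{-1}\sigma(b)$, $\sigma(b)$ and $c\sigma(b)$ are then far apart and in order, so by (H3) the centre of these three points is near $\pr_\omega(\sigma(b))$. The tripod problem for $c^{-1}\sigma c$, $\sigma$, $c\sigma c^{-1}$ in $G_\nu$ therefore covers $\pr_\omega(\sigma(B))$ by flats $\tau(B')g$ with $\tau(B')\le G_\nu$. We need only those points $\tau(b')g$ that lie in $G_\omega$, and for these $\tau(b')$ is near $G_\omega$. Apply (i) to $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two} in case {\rm(S)}]
Call a lift \emph{elliptic} if its image fixes a vertex.

\case{1} All the given lifts are elliptic.

Choose a fixed vertex for each, and induct on the size of the subtree they span, allowing $B$ to vary. If this subtree is a point, we are done. Otherwise one of the chosen vertices, say the vertex $\nu$ of $\sigma$, has a neighbour $\nu'$ lying on the paths from $\nu$ to all the other chosen vertices. If $\nu$ is a wall, a subgroup of finite index in $\sigma(B)$ fixes $\nu'$, and the subtree shrinks.

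Suppose instead that $\nu'=\omega$ is a wall. In the proximity problem, Lemma~\ref{cross} shows that $\sigma(b)$ is near $G_\omega$ for every $b$ we must cover. Lemmas~\ref{wall}(i) and~\ref{coset} reduce us to instances in which $\sigma$ fixes $\omega$. In the tripod problem, with $\sigma=\sigma_1$, Lemma~\ref{cross} and (H2) let us replace $\sigma_1(b)$ by its projection. By Lemma~\ref{wall}(ii) this is a point $\tau(b')g$ of one of finitely many flats. By (H1) the centre we want is near $\mu(\tau(b'),\sigma_2(b'),\sigma_3(b'))g$, and $\tau$ fixes $\omega$. Again the subtree has shrunk.

\case{2} Some lift is not elliptic.

A non-elliptic lift $\sigma$ translates an axis in $T$ according to a non-zero homomorphism $\theta\colon B\to\Z$. Suppose the axes of $\sigma$ and $\sigma'$ share an end. Then each $\sigma(b)^{-1}\sigma'(b)$ fixes that end. No non-trivial element of $H$ fixes a ray, so the $H$-stabilizer of the end is trivial or is generated by an element $c$ that is hyperbolic on $T$. Hence either $\sigma=\sigma'$, or both lifts normalize $\langle c\rangle$, differ by elements of it, and have the same axis as $c$. In these cases call the lifts \emph{coaxial}. A search will reveal that two lifts are coaxial if they are, and following their axes will reveal that they have no common end if they are not. So we can decide which ends coincide.

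The proximity problem for coaxial lifts was solved in Section~\ref{base}. In all other cases, with $\sigma$ non-elliptic, $d_T(\sigma(b)o,\sigma'(b)o)$ is at least $|\theta(b)|$ minus a bounded amount. Since the orbit map is Lipschitz on fibres, the $b$ we must cover lie in a slab.

For the tripod problem, discard slabs so that $|\theta_i(b)|$ is as large as we wish for each non-elliptic $\sigma_i$. Treat each pattern of signs of the $\theta_i(b)$ separately. Then $\sigma_i(b)o$ is near a point far along the ray to a specified end $\eta_i$.

Suppose two of these ends coincide, say $\eta_1=\eta_2$. We may assume $\sigma_1\ne\sigma_2$. The centre $m$ of the $\sigma_i(b)$ is near the line $\sigma_1(b)\langle c\rangle$, where $\langle c\rangle$ is the $H$-stabilizer of $\eta_1$. The orbit map is a quasi-isometric embedding on this line. By \eqref{bbt}, $mo$ is near the median of the $\sigma_i(b)o$, and so near some $\sigma_i(b)o$ with $\eta_i=\eta_1$. Thus $m$ is near that $\sigma_i(b)$.

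Suppose the ends are distinct. On the ray from $o$ to each $\eta_i$ choose a wall $\omega_i$ beyond the chosen fixed vertices and the other rays, and a second wall $\omega_i'$ beyond $\omega_i$. We may assume $\sigma_i(b)o$ lies beyond $\omega_i'$. In each fibre, the projection of $G_{\omega_i'}$ to $G_{\omega_i}$ has bounded diameter. Otherwise the two lines would fellow-travel for long enough to force $H_{\omega_i}\cap H_{\omega_i'}\ne1$. By Lemma~\ref{cross}, a shortest path from $\sigma_i(b)$ to $G_{\omega_i}$ passes near $G_{\omega_i'}$. So $\sigma_i(b)$ and $\tau_{\omega_i'}(b)$ have nearby images under $\pr_{\omega_i}$. By Lemma~\ref{cross} and (H2), replacing $\sigma_i$ by $\tau_{\omega_i'}$ moves the centre a bounded distance. Doing this for each non-elliptic lift brings us to Case~1.
\end{proof}

\section{Solving the two problems: $\R$-trees}\label{real}

Assume (R). If $\chi(B)=0$, we can work in the simpler pair $(\pi^{-1}(\ker\chi),H)$. So suppose $\chi(B)\ne0$. Since we may discard slabs and the two signs are symmetric, it suffices to deal with those $b$ for which $\chi(b)$ is large. We use the tree in which elements over $b$ scale by $\rho(b)=\lambda^{-\chi(b)}$.

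Each lift $\sigma$ contains a contraction. So $\sigma(B)$ has a unique fixed point $x_\sigma$, and
\begin{equation}\label{converge}
d_T(\sigma(b)o,x_\sigma)=\rho(b)\,d_T(o,x_\sigma).
\end{equation}
By (c), distances between translates of such points can be computed to any precision. Let $L$ be a Lipschitz constant for the orbit map $H\to T$.

Say that a lift $\tau$ \emph{guards} $\sigma$ if $x_\tau\ne x_\sigma$ and $\tau(B)$ fixes the direction at $x_\tau$ containing $x_\sigma$. Choose a basis $b_0,\dots,b_r$ of $B$ with $\chi(b_0)>0$ and $\chi(b_i)=0$ for $i>0$. Then $\tau$ guards $\sigma$ exactly when $[x_\tau,x_\sigma]$ and all the $[x_\tau,\tau(b_i)x_\sigma]$ share an initial segment $I$ of some length $\varepsilon>0$. If this holds, we can confirm it and find such an $\varepsilon$. Moreover $\tau(b_0)I\subseteq I$, and the other $\tau(b_i)$ fix $I$ pointwise. So
\[
Y=\bigcup_{n\ge0}\tau(b_0)^{-n}I
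\]
is a $\tau(B)$-invariant ray. It is the only such ray from $x_\tau$ in its direction.

\begin{lemma}\label{guard}
Suppose $\tau$ guards $\sigma$, and $x_{\sigma'}$ is not in the direction at $x_\tau$ containing $x_\sigma$. We can compute $n$ such that $[\sigma(b),\sigma'(b)]$ passes near $\tau(b)$ whenever $\chi(b)\ge n$.
\end{lemma}

\begin{proof}
For $h\in H$, let $\hgt(h)$ be the distance from $x_\tau$ to the projection of $ho$ to $Y$. This is an $L$-Lipschitz function. By \eqref{bbt}, its values along a geodesic are within $\kappa$ of the interval spanned by its values at the ends.

Put $h=\tau(b)^{-1}\sigma(b)$ and $h'=\tau(b)^{-1}\sigma'(b)$. The point $hx_\sigma=\tau(b)^{-1}x_\sigma$ projects at least $\varepsilon/\rho(b)$ along $Y$, while $h'x_{\sigma'}$ projects to $x_\tau$. Hence
\[
\hgt(h)\ge\varepsilon/\rho(b)-d_T(o,x_\sigma),\qquad \hgt(h')\le d_T(o,x_{\sigma'}).
\]
So there is a bound $K$ for $\hgt$ on $[1,h']$. Let $\delta$ be a hyperbolicity constant for $H$, and choose $n$ so that $\hgt(h)>K+\kappa+2L\delta$ whenever $\chi(b)\ge n$. Let $h_*$ be the value of $h$ for one such $b$.

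Now take any such $b$ and a point $z\in[1,h]$ within $\delta$ of both $[1,h']$ and $[h,h']$. Then $\hgt(z)\le K+L\delta$, whereas $\hgt>K+2L\delta$ on $[h,h_*]$. So $z$ is not within $\delta$ of $[h,h_*]$, and must be within $\delta$ of $[1,h_*]$. Therefore $[h,h']$ passes within $|h_*|+2\delta$ of $1$. Multiply on the left by $\tau(b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two} in case {\rm(R)}]
Lifts with the same fixed point $x$ differ by elements of $H_x$. So they are equal, or $x$ is a branch point. In the latter case they can be conjugated together into one of finitely many known, finitely generated stabilizers. Thus equality of fixed points can be confirmed by a search, and both problems are solved for lifts with a common fixed point.

For the proximity problem, run this search alongside a search for a positive lower bound on $d_T(x_\sigma,x_{\sigma'})$. If the second succeeds, then \eqref{converge} and
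\[
d_T(\sigma(b)o,\sigma'(b)o)\le L\rho(b)\,d(\sigma(b),\sigma'(b))
\]
show that $d(\sigma(b),\sigma'(b))>N$ once $\chi(b)$ exceeds a computable bound.

For the tripod problem, first replace $B$ by its subgroup of squares. We claim that there are lifts $\tau_1,\tau_2,\tau_3$ with a common fixed point $x$ such that each $\tau_i$ equals or guards $\sigma_i$, and no direction at $x$ contains two of the $x_{\sigma_i}$.

Let $x$ be the median of the $x_{\sigma_i}$, and put $\tau_i=\sigma_i$ if $x_{\sigma_i}=x$. If $x$ is a branch point, then by (a) and (b) the stabilizer of each direction at $x$ maps isomorphically to $Q$, and these stabilizers provide the other $\tau_i$. If not, then $x=x_{\sigma_j}$ for some $j$. Having passed to squares, $\sigma_j(B)$ fixes each of the at most two directions at $x$, so we can take every $\tau_i$ to be $\sigma_j$. This proves the claim.

We can find such lifts by search, since each required property can be confirmed. Only distinctness of directions needs comment. Suppose $\tau_i$ guards $\sigma_i$ and $\tau_j$ guards $\sigma_j$. If $\tau_i\ne\tau_j$, the two directions differ by (a). If $\tau_i=\tau_j$, then uniqueness of the invariant ray shows that $[x,x_{\sigma_i}]\cap[x,x_{\sigma_j}]$ has length either $0$ or at least $\min(\varepsilon_i,\varepsilon_j)$, and we can tell which.

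By Lemma~\ref{guard} and (H2), replacing the $\sigma_i$ by the $\tau_i$ one at a time moves the centre a bounded distance when $\chi(b)$ is large. The $\tau_i$ have a common fixed point, so we are done.
\end{proof}

\section{Bridging long excursions}\label{bridge}

We now prove Proposition~\ref{abelian}. All elements in this section lie in $\pi^{-1}(P)$, for which we fix a finite symmetric generating set. Here \emph{bounded} means bounded in terms of $u$ and $P$. Put
\[
F(x)=uxu^{-1},\qquad D(x)=d(x,Fx)=|(x^{-1}ux)u^{-1}|.
\]
So $D(x)$ measures the length of the conjugate $x^{-1}ux$. Because $P$ is abelian, $F$ preserves each fibre. It is $K$-bi-Lipschitz there for a computable $K$, and it commutes up to bounded error with right multiplication by any given element.

\begin{lemma}\label{retract}
There are a map $r\colon\pi^{-1}(P)\to\pi^{-1}(P)$ preserving fibres and a computable finite symmetric set $\Sigma$ such that, for all $x$:
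\begin{enumerate}[\rm(i)]
\item $r(x)$ is near $[x,Fx]$, $D(r(x))\le D(x)$, and $r(1)=1$;
\item $r(x)$ is near $[F^{-1}r(x),Fr(x)]$;
\item $r(x)^{-1}r(xs)\in\Sigma$ for every generator $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\mu(F^{-1}x,x,Fx)$, and let $r(x)$ minimize $D$ on $[x,m]$. Then (i) holds.

The segment $[x,m]$ is near both $[x,Fx]$ and $[x,F^{-1}x]$. By (H1) its image under $F$ is near $[Fx,x]$. So if $y\in[x,m]$ is at distance $t$ from $x$, then $Fy$ is near the point of $[x,Fx]$ at some distance $f(t)$ from $x$, where $f(0)=D(x)$ and $f$ is coarsely Lipschitz and coarsely non-increasing. We have $D(y)=|f(t)-t|+O(1)$, and $f(t)-t$ coarsely decreases at rate at least one. It follows that
\begin{equation}\label{valley}
d(y,r(x))\le D(y)+O(1)\qquad\text{for } y\in[x,m].
\end{equation}
It also follows that either $D(r(x))$ is bounded, or $r(x)$ is near $m$ and the points $x,m,Fm,Fx$ occur in this order, up to bounded error, along $[x,Fx]$.

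In the first case (ii) is clear. In the second, $Fm$ is near $[m,Fx]$. Also $m$ is near $[x,Fm]$, so $F^{-1}m$ is near $[F^{-1}x,m]$. As $m$ is near $[F^{-1}x,Fx]$, it is near $[F^{-1}m,Fm]$, which gives (ii).

Right multiplication by $s$ takes $m$ and $[x,m]$ near their counterparts for $xs$. If $D(r(x))$ is bounded, so is $D(r(x)s)$, and \eqref{valley} for $xs$ shows that $r(x)s$ is near $r(xs)$. The case where $D(r(xs))$ is bounded is symmetric. Otherwise $r(x)s$ and $r(xs)$ are both near $ms$. This proves (iii).
\end{proof}

By Proposition~\ref{two}, a subgroup $P_0$ of finite index in $P$ has a lift $\sigma$. Choose a finite union $Z$ of right cosets of $\sigma(P_0)$ that contains $1$ and meets each fibre once. Right multiplication by a given element moves $Z$ into a bounded neighbourhood of itself. The same holds, with the same bound, for every left translate of $Z$.

For $\gamma\in Hu$, let $M(\gamma)$ be the set of centres of the triples in which the fibres meet $\gamma^{-1}Z$, $Z$ and $\gamma Z$. Using (H1) and the tripod problem for $\gamma^{-1}\sigma\gamma$, $\sigma$, $\gamma\sigma\gamma^{-1}$, we can cover $M(\gamma)$ by finitely many flats.

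\begin{lemma}\label{jump}
There are computable $R$ and $C$ with the following property. Suppose $x_0,\dots,x_n$ lie in the image of $r$, with $x_i^{-1}x_{i+1}\in\Sigma$ and $D(x_i)>R$ throughout. Put $\gamma=x_0^{-1}ux_0$. Then $x_0^{-1}x_n=\gamma^jy$ for some $j\in\Z$ and some $y$ within $D(x_n)+C$ of $M(\gamma)$.
\end{lemma}

\begin{proof}
None of the bounds below depends on $R$ or $n$, and we take $R$ large compared with all of them.

Let $x$ be one of the $x_i$. By Lemma~\ref{retract}(ii), (H1) and (H4), the points $F^kx$ with $|k|\le5$ lie in order near a geodesic. Consecutive ones are at least $R/K^5$ apart. For $z$ in the fibre of $x$, call $\mu(F^{-4}x,z,F^4x)$ the \emph{foot} of $z$. It is near the projection of $z$ to $[F^{-4}x,F^4x]$. We have:
\begin{itemize}
\item[$(*)$] If the foot $p$ of $z$ is near $[F^{-1}x,F^2x]$, then the foot of $F^{\pm1}z$ is near $F^{\pm1}p$.
\end{itemize}
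Indeed, $Fp$ is near the projection of $Fz$ to $[F^{-3}x,F^5x]$ by (H1). It lies deep inside the part of that geodesic which fellow-travels $[F^{-4}x,F^4x]$, so it is near the projection to the latter as well. The same argument applies to $F^{-1}$.

Let $z_{i,j}$ be the point of $u^jx_0Z$ in the fibre of $x_i$. By our observation about translates of $Z$, the point $z_{i,j}x_i^{-1}x_{i+1}$ is near $z_{i+1,j}$, and $Fz_{i,j}=(uz_{i,j})u^{-1}$ is near $z_{i,j+1}$. These bounds do not depend on $i$ or $j$.

We claim that for each $i$ there is $j$ such that the foot of $z_{i,j}$ is within a bounded distance $C_1$ of $[x_i,Fx_i]$. For $i=0$ take $z_{0,0}=x_0$. Suppose $j$ works for $i$, and write $x=x_{i+1}$. Multiplying on the right by $x_i^{-1}x$ and using (H1), we see that the distance from the foot of $z_{i+1,j}$ to $[x,Fx]$ is bounded in terms of $C_1$. As $R$ is large, this foot lies alongside one of $[F^{-1}x,x]$, $[x,Fx]$ and $[Fx,F^2x]$. Being near $[F^{-4}x,F^4x]$, it is near that segment with a bound that does not involve $C_1$. By $(*)$, the foot of one of $z_{i+1,j+1}$, $z_{i+1,j}$ and $z_{i+1,j-1}$ is near $[x,Fx]$, again with a bound that does not involve $C_1$. Taking $C_1$ to exceed this bound proves the claim.

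Apply the claim with $i=n$, and let $p$ be the foot of $z_{n,j}$. By $(*)$ the feet of $z_{n,j-1},z_{n,j},z_{n,j+1}$ are near $F^{-1}p,p,Fp$. These occur in order, and they are far apart because
\[
d(p,Fp)\ge d(p,Fx_n)+d(x_n,p)/K-O(1)\ge R/K-O(1).
\]
By (H3), $\mu(z_{n,j-1},z_{n,j},z_{n,j+1})$ is near $p$, so it is within $D(x_n)+O(1)$ of $x_n$. Since $u^{j+k}x_0Z=x_0\gamma^j(\gamma^kZ)$, this centre lies in $x_0\gamma^jM(\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{abelian}]
Increase $R$ so that $R\ge|vu^{-1}|$. Choose $N\ge R$ such that $D(x)\le R$ implies $D(xs)\le N$ for all $s\in\Sigma$, and also implies $d(x,r(x))\le N$. The set
\[
V=\{\gamma\in Hu:|\gamma u^{-1}|\le N\}
\]
is finite and contains $u$ and $v$. For each $\gamma\in V$, compute a finite union of flats $W(\gamma)\subseteq\pi^{-1}(P)$ containing $\gamma^{\pm1}$, the set $\Sigma$, the $N$-ball of $H$, and the $(N+C)$-neighbourhood of $M(\gamma)$. Form a graph with vertex set $V$ and with an edge from $\gamma$ to $\gamma'$, labelled $y$, whenever $y\in W(\gamma)$ and $\gamma y=y\gamma'$.

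The product of the labels along a path from $u$ to $v$ conjugates $u$ to $v$. Conversely, every conjugator $w\in\pi^{-1}(P)$ arises in this way. To see this, apply $r$ to the prefixes of a word for $w$. We get a sequence $1=x_0,\dots,x_l=r(w)$ with steps in $\Sigma$ and with $D\le R$ at both ends. Each maximal run on which $D>R$ begins and ends at points with $D\le N$, so Lemma~\ref{jump} replaces it by a path in the graph. Every step outside these runs is an edge, and so is the last step from $r(w)$ to $w$.

It remains to make the graph finite. A point $\tau(b)g$ of a flat in $W(\gamma)$ conjugates $\gamma$ to $\gamma'$ exactly when
\[
\tau(b)^{-1}\cdot\gamma\tau(b)\gamma^{-1}=g\gamma'g^{-1}\gamma^{-1}.
\]
The proximity problem for $\tau$ and $\gamma\tau\gamma^{-1}$ gives the set of such points as a finite union of flats $\tau(B')y$, with $\tau(B')$ centralizing $\gamma$. Replace each such family of edges by one edge labelled $y$, together with loops at $\gamma$ labelled by a finite symmetric generating set of $\tau(B')$.

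We now have a finite, computable graph. A conjugator exists if and only if $u$ and $v$ lie in one component. Taking $v=u$, the centralizer of $u$ in $\pi^{-1}(P)$ is the image of the fundamental group of the graph, based at $u$.
\end{proof}

\section{Polycyclic groups of outer automorphisms}\label{poly}

For free groups, Proposition~\ref{vabelian} is due to Bestvina, Feighn and Handel \cite{BFH2}. We follow the later proof in \cite{Al}, which counts powers occurring inside words. Assume $H$ is not cyclic.

For $h\ne1$ let $\|h\|$ be its stable translation length in the Cayley graph of $H$. These numbers are bounded away from $0$. An \emph{axis} of $h$ is a geodesic joining its fixed points at infinity. Define
\[
\tw(h)=\sup\frac{\text{diameter of the projection of an axis of $h$ to an axis of $c$}}{\|c\|},
\]
where the supremum is over all $c\in H$ that do not commute with $h$, and all choices of axes. It is finite, because these diameters are $O(\|h\|+\|c\|)$. Put $\sz(h)=\log\|h\|+\tw(h)$. This depends only on the conjugacy class of $h$.

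An injective homomorphism $\alpha$ that is a quasi-isometric embedding lowers $\sz$ by at most an additive constant. For if $x$ and $c^nx$ are close to the axes of both $h$ and $c$, then $\alpha(x)$ and $\alpha(c)^n\alpha(x)$ are close to the axes of both $\alpha(h)$ and $\alpha(c)$. Define the \emph{drift} of $\psi\in\Out(H)$ to be
\[
\sup_{h\ne1}\ \limsup_{n\to\infty}\frac{\sz(\psi^nh)}{n}.
\]

\begin{lemma}\label{drift}
For each pair $(G,H)$ there is $\varepsilon>0$ such that every element of infinite order in the image of $Q\to\Out(H)$ has drift at least $\varepsilon$.
\end{lemma}

\begin{proof}
We may pass to finite index and use the induction of Section~\ref{prelim}. At level $0$ there is nothing to prove. Let $q\in Q$ have image $\psi$ of infinite order.

In case (R), induction applies if $\chi(q)=0$. Otherwise $\psi$ multiplies translation lengths in one of the two trees by at least its $\lambda$, so the drift is at least $\log\lambda$.

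In case (S), arrange that the image of $Q$ in each $\Out(H_\nu)$ is torsion-free. If $q$ has non-trivial image in one of these, use induction and quasiconvexity. Otherwise, for each vertex $\nu$ there is $t_\nu\in G_\nu$ over $q$ that centralizes $H_\nu$. An element over $q$ that fixes an edge $[\nu,\nu']$ can be written as $t_\nu a=t_{\nu'}a'$ with $a\in H_\nu$ and $a'\in H_{\nu'}$. Hence $t_\nu^nt_{\nu'}^{-n}=a^{-n}a'^n$. Given $h\ne1$, multiply these equations along the path from $o$ to $ho$, taking $t_{ho}=ht_oh^{-1}$. This gives $a_1,\dots,a_k\in H$ with
\[
t_o^nht_o^{-n}=a_1^n\cdots a_k^nh\qquad\text{for all }n.
\]
Delete trivial $a_i$ and merge commuting neighbours. Up to conjugacy we may also merge $a_k$ with $ha_1h^{-1}$ if these commute and $k\ge2$. Continue for as long as possible. If we finish with $k=1$, then $a_1$ does not commute with $ha_1h^{-1}$. For otherwise it would commute with $h$, and the automorphic images $a_1^nh$ of $h$ would be arbitrarily high powers.

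So if $k\ge1$ at the end, (H4) shows that for large $n$ an axis of $a_1^n\cdots a_k^nh$ follows an axis of $a_1$ for $n-O(1)$ periods and then leaves it. The drift is then at least $1$. If $k=0$ for every $h$, then $\psi$ fixes every conjugacy class, and so is trivial by \cite{MO}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vabelian}]
The remaining argument is standard (cf.\ \cite{Co}). A polycyclic group $\Pi$ that is not virtually abelian has a free abelian subgroup $A$ and an element $t$ that normalizes $A$ and acts on it with infinite order. To see this, take $A$ of maximal rank among the free abelian subgroups whose normalizers have finite index. If no such $t$ exists for this $A$, then $A$ is central in a subgroup $\Pi_0$ of finite index. The preimage of an infinite abelian normal subgroup of $\Pi_0/A$ is nilpotent and, by maximality, not virtually abelian. So it contains a Heisenberg group, which provides the required pair.

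Suppose such a $\Pi$ lies in $\Out(H)$. Its stable word length restricts to a $t$-invariant seminorm on $A$. Each generator of $\Pi$ changes $\sz$ by at most a constant, so the drift is at most a constant times this seminorm. By Lemma~\ref{drift}, applied to the preimage of $A$ in $\Aut(H)$, the seminorm is bounded away from $0$ on $A\smallsetminus\{1\}$. It therefore extends to a norm on $A\otimes\R$. So $t$ has finite orbits on $A$, a contradiction.
\end{proof}

\section{The algorithm: completing the proofs of Theorems~\ref{main} and~\ref{orbit}}\label{alg}

Let $G$ and $H$ be as in Theorem~\ref{main}. Replace $H$ by a torsion-free characteristic subgroup of finite index. Then $Q=G/H$ is still virtually polycyclic. In virtually polycyclic groups one can decide conjugacy and compute centralizers, intersections and kernels \cite{BCRS}. This settles the theorem when $H$ is cyclic, so assume it is not.

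Then $H$ has trivial centre. Let $E$ be the image of $G$ in $\Aut(H)$, and let $\bar Q=E/H$. The natural map from $G$ to the fibre product $E\times_{\bar Q}Q$ is an isomorphism. By Proposition~\ref{vabelian}, $\bar Q$ has a free abelian normal subgroup $A$ of finite index. So Proposition~\ref{abelian} applies to $E$.

\medskip
\noindent\textbf{Input:} Words $u$ and $v$ on the generators of $G$.

\step{1} Decide whether $\pi(u)$ and $\pi(v)$ are conjugate in $Q$. If not, answer no. Otherwise conjugate $v$ so that both have the same image $q$.

\step{2} Compute $J=C_Q(q)$ and its image $\bar J\le\bar Q$. The image $\bar q$ of $q$ is central in $\bar J$, so $P=\langle\bar q,\bar J\cap A\rangle$ is abelian. Its preimage $J_0$ in $J$ has finite index. Find $t_1,\dots,t_m\in G$ with $J=\bigsqcup_iJ_0\pi(t_i)$.

\step{3} For each $i$, use Proposition~\ref{abelian} to decide whether the images of $u$ and $t_ivt_i^{-1}$ in $E$ are conjugate by an element over $P$. Answer yes if this happens for some $i$, and no otherwise.

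\medskip
Every conjugator from $u$ to $v$ maps into $J$, so it has the form $wt_i$ with $\pi(w)\in J_0$, and Step~3 detects it. Conversely, suppose Step~3 finds a conjugator $e\in E$. Choose $j\in J_0$ with the same image in $\bar Q$. As $j$ commutes with $q$, the element $(e,j)\in G$ conjugates $u$ to $t_ivt_i^{-1}$. So the algorithm is correct.

For centralizers, take $v=u$. The group $C_G(u)\cap\pi^{-1}(J_0)$ maps onto the centralizer computed in Proposition~\ref{abelian}, and its kernel is $\{1\}\times\ker(J\to\bar Q)$. So we can compute a finite generating set for it. Adding one element $(e,j)t_i$ for each $i$ at which Step~3 succeeds gives generators for $C_G(u)$. This proves Theorem~\ref{main}. \qed

\begin{proof}[Proof of Theorem~\ref{orbit}]
We may assume $H$ is not cyclic. If $\Gamma\le\Aut(H)$ has virtually polycyclic image in $\Out(H)$, then Theorem~\ref{main} applies to $G=\Gamma\cdot\Inn(H)$. Elements $h,h'$ of $H\cong\Inn(H)$ are conjugate in $G$ exactly when some element of $\Gamma$ takes $h$ to a conjugate of $h'$.

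If $\Gamma\le\Aut(F_n)$ does not contain $F_2$, then neither does its image in $\Out(F_n)$. That image is then virtually solvable \cite{BFH3}, and so finitely generated and virtually abelian \cite{BFH2}.
\end{proof}

\begin{remark}
Steps 1--3 use little about $Q$. They solve the conjugacy problem in any extension of a non-cyclic torsion-free hyperbolic group $H$ by a finitely presented group $Q$ which has solvable conjugacy problem, computable centralizers, and virtually polycyclic image in $\Out(H)$.
\end{remark}

\end{document}
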